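\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Sp{\mathbb S^2}
\newcommand\EE{\mathcal E}
\newcommand\LL{\mathcal L}
\newcommand\II{\mathcal I}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\dd{\,\mathrm d}
\newcommand\fin{f_{\mathrm{in}}}
\newcommand\hin{h_{\mathrm{in}}}
\newcommand\br[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theo]{Remarks}

\begin{document}

\title[The Boltzmann equation at critical integrability]{Exponential stability and non-uniqueness for the Boltzmann equation at critical integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

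\begin{abstract}
We prove that the Maxwellian equilibrium of the hard-sphere Boltzmann equation in the torus is stable under perturbations that are small in $L^1_vL^3_x(1+|v|^k)$, $k>2$. The exponent $3$ is the scaling-critical one, and the data may be unbounded and contain vacuum. Global solutions exist and stay close to equilibrium in $L^1_vL^3_x(1+|v|)$. For every $k>2$ they all converge in $L^1_vL^2_x(1+|v|^k)$ at the rate of the linearized spectral gap.

We then show that these solutions are not unique in general, even for perturbations arbitrarily small in $L^1_vL^4_x(1+|v|^k)$.

Hence, in the critical space conjectured by Gualdani, Mischler and Mouhot, global existence and relaxation to equilibrium hold, while uniqueness fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem at hand}
We study the equation
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f):=\int_{\R^3}\int_{\Sp}\big[f(v')f(v'_*)-f(v)f(v_*)\big]|v-v_*|\dd\sigma\dd v_*
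\end{equation}
for $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$, where $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. A density is \emph{normalized} if it has the total mass, momentum and energy of $\mu$. We write
\[
m_l=1+|v|^l,\qquad \|h\|_{q,l}=\|h\|_{L^1_vL^q_x(m_l)}=\int_{\R^3}m_l\,\|h(\cdot,v)\|_{L^q(\T^3)}\dd v .
\]

Gualdani, Mischler and Mouhot \cite[Theorem 1.1]{GMM} proved that \eqref{BE} is globally well-posed when $\|\fin-\mu\|_{\infty,k}$ is small and $k>2$. Their solutions relax exponentially, at the sharp rate if $k$ is large. They close their paper by asking whether $L^\infty_x$ can be lowered to $L^p_x$ with $p$ finite, and they conjecture that the critical exponent is $p=3$. This is the only exponent for which the $L^1_vL^p_x$ norm on the whole space is invariant under the symmetries $f\mapsto ab^3f(at/b,ax,bv)$ of the equation. We determine what happens at $p=3$.

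\subsection{Motivation}
The theory near equilibrium, begun by Ukai \cite{U}, mostly concerns data that are bounded in $x$. This includes the large-amplitude results of Duan, Huang, Wang and Yang \cite{DHWY} and of Cao \cite{C}. On the torus, the local theory of Qi \cite{Qi} for singular data is also set in a weighted $L^1_vL^\infty_x$ space.

The closest result for unbounded data is due to Chen, Shen and Zhang \cite{CSZ}. In the whole space, they prove global well-posedness near a Maxwellian in $L^2_vH^s_x$ with a Gaussian weight for $s>1$, and they show that the flow is not uniformly continuous for $s<1$. Their well-posedness class thus requires more than one derivative and lies in $L^6_x$. Critical spaces have been reached near vacuum in the whole space, for various kernels \cite{A,CDP,HJKL,N}. Those works rely on dispersion at infinity, which the torus lacks.

Non-uniqueness for \eqref{BE} was proved recently by OpenAI \cite{O1,O2}, without any perturbative restriction. The datum of \cite{O1} is a hierarchy of cold jets with density of order $1/s$ at scale $s$, the size at which $L^3_x$ integrability fails. A vanishing seed is amplified there by a branching cascade of collisions. We also use a truncated hierarchy of cold jets, and we also separate the jets from the scattered particles. For small data, however, a typical scattered particle is unlikely to meet a jet again, so we need a different amplifier.

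\subsection{Main results}
The paper has three parts.

\smallskip\noindent\emph{Section 2.} We bound the gain term, integrated along characteristics, by the dissipation that the loss term produces. The bound is critical, uniform in time, and needs no lower bound on the density.

\smallskip\noindent\emph{Section 3.} We deduce existence, stability and exponential decay (Theorem~\ref{T1}).

\smallskip\noindent\emph{Section 4.} We construct two solutions with the same datum (Theorem~\ref{T2}).

\smallskip Fix $k>2$. We work in the space $\EE\supset L^1_vL^3_x(m_k)$ with norm
\[
\|h\|_\EE=\|h\|_{3,1}+\|h\|_{2,k}.
\]
Write $Q(f,f)=Q^+(f,f)-fRf$ with $Rf=4\pi\,|\cdot|*_vf$, and set
\[
u^\sharp(t,x,v)=u(t,x+tv,v),\qquad Ju=\int_0^Tu^\sharp\dd t .
\]

\begin{defin}
A \emph{solution} on $[0,T]$ with datum $\fin\in\EE$ is a function $f\ge0$ such that $JQ^+(f,f)\in\EE$ and
\[
f^\sharp(t)+\int_0^t(fRf)^\sharp=\fin+\int_0^tQ^+(f,f)^\sharp,\qquad 0\le t\le T.
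\]
It is \emph{global} if this holds for every $T$.
\end{defin}

A solution belongs to $C([0,T];\EE)$, and its gain and loss terms are integrable against $m_k$. In particular it conserves mass, momentum and energy. Let $\lambda>0$ be the spectral gap of the linearized equation in $L^2(\mu^{-1/2})$; see \eqref{GMMlin}.

\begin{theo}[Nonlinear stability]\label{T1}
For every $k>2$ there are $\eta,C>0$ such that the following holds for every normalized $\fin\ge0$ with $\|\fin-\mu\|_\EE\le\eta$.
\begin{itemize}
\item[(i)] There is a global solution.
\item[(ii)] Every global solution satisfies, for all $t\ge0$,
\[
\|f_t-\mu\|_{\EE}\le C\|\fin-\mu\|_\EE,\qquad \|f_t-\mu\|_{2,k}\le Ce^{-\lambda t}\|\fin-\mu\|_{2,k},
\]
and $\|f_t-\mu\|_\EE\to0$ as $t\to\infty$.
\item[(iii)] If one solution lies in $L^1_{loc}([0,\infty);L^\infty_xL^1_v(m_3))$, it is the only one.
\end{itemize}
\end{theo}

\begin{theo}[Non-uniqueness]\label{T2}
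For all $k>2$ and $\eta>0$ there is a normalized $\fin\ge0$ with $\|\fin-\mu\|_{4,k}\le\eta$ that has two distinct global solutions. They already differ on an initial interval on which both are bounded in $L^1_vL^4_x(m_k)$.
\end{theo}

\begin{rems}
(1) The close-to-equilibrium solutions of \cite{GMM} satisfy the condition in (iii). So (ii) applies to them, and gives the sharp rate in $\|\cdot\|_{2,k}$ without assuming $k$ large.

(2) The space $\EE$ contains $L^2_vH^s_x(\mu^{-1/2})$ for all $s\ge1/2$.

(3) By interpolation, the decay is exponential in $\|\cdot\|_{p,1}$ for all $p<3$. At the level of $L^3_x$ we obtain no rate, and we propagate only the weight $m_1$.

(4) We do not revisit the weakly inhomogeneous regime or the conditional $H$-theorem of \cite{GMM}.
\end{rems}

\section{The gain term along characteristics}

\subsection{Notation and definitions}
Let $\br v=1+|v|$, $D=\partial_t+v\cdot\nabla_x$, $\nu=R\mu$, $\nu_0=\min\nu$ and $w_*=w(v_*)$. We order the incoming velocities and define $G$ by
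\[
\int G(u,w)\,\phi\dd v=2\int_{|v|\ge|v_*|}\int_{\Sp}u\,w_*\,|v-v_*|\,\phi(v')\dd\sigma\dd v_*\dd v .
\]
Then $Q^+(f,f)=G(f,f)$. We also set $Ku=G(\mu,u)+\mu Ru$.

We use two classical facts. The first is Carleman's formula for the symmetric bilinear gain term,
\begin{equation}\label{Carl}
Q^+(f,g)(v)=C\int_{\R^3}\frac{f(v')}{|v-v'|}\int_{v+(v'-v)^\perp}g\ \dd v'.
\end{equation}
The second is the sharp Povzner inequality \cite{BGP}, in the form used in \cite[Section 4.4]{GMM}: for $l>2$,
\[
\int_{\Sp}(|v'|^l+|v'_*|^l)\dd\sigma\le\frac{16\pi}{l+2}(|v|^2+|v_*|^2)^{l/2}.
\]
With $\kappa_l=4/(l+2)<1$, it gives for $u,w\ge0$
\begin{equation}\label{Povz}
\|G(u,w)\|_{1,l}\le\kappa_l\|uRw\|_{1,l}+C\int\br v^{l-1}\br{v_*}^2u\,w_*\dd x\dd v\dd v_* .
\end{equation}

A \emph{cutoff} is a factor $\chi=\theta(t,x)\one_{|v|^2+|v_*|^2\le n^2}$, with $0\le\theta\le1$, inserted in the collision kernel. Inequality \eqref{Povz} and Propositions~\ref{Pgain} and~\ref{Papriori} hold with any cutoff, with the same proofs and constants. One only has to include $\chi$ in the function $w$ of Lemma~\ref{Ltwo}.

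\subsection{Estimates for two incoming velocities}
The first lemma is a dual form of the $L^2$ averaging lemma \cite{GLPS}.

\begin{lem}\label{Lav}
Let $B_\sigma(x)=\int_0^TE(t,x+t(c+r\sigma))\dd t$, with $c\in\R^3$ and $r>0$. Then, with $C$ independent of $T,c,r$,
\begin{align*}
\int_{\Sp}\|B_\sigma\|_{3}\dd\sigma&\le C\|E\|_{L^1_{t,x}}+Cr^{-1/2}\|E\|_{L^2_{t,x}},\\
\int_{\Sp}\|B_\sigma\|_{2}\dd\sigma&\le C\|E\|_{L^1_{t,x}}+Cr^{-1/2}\|E\|_{L^2_tL^{3/2}_x}.
\end{align*}
\end{lem}

\begin{proof}
The mean of $B_\sigma$ is bounded by $\|E\|_{L^1}$. For $\xi\in\mathbb Z^3\setminus\{0\}$, the variable $\xi\cdot\sigma$ is uniformly distributed on $[-|\xi|,|\xi|]$. Plancherel's theorem in $t$ therefore gives
\[
\int_{\Sp}|\hat B_\sigma(\xi)|^2\dd\sigma\le\frac{2\pi}{r|\xi|}\int_0^T|\hat E(t,\xi)|^2\dd t.
\]
We conclude with the embeddings $H^{1/2}\subset L^3$ and $L^{3/2}\subset H^{-1/2}$.
\end{proof}

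\begin{lem}\label{Ltwo}
Fix $v,v_*$ with $\rho=|v-v_*|>0$. Let $u,w\ge0$ be functions of $(t,x)$, with $w(t,x)\le W(x-tv_*)$ and $\|W\|_3\le A$. Set
\[
B_\sigma(x)=\rho\int_0^T(uw)(t,x+tv')\dd t,\qquad d_q(u)=\rho\int_0^T\!\!\int_{\T^3}w\,u^q .
\]
Then, with constants independent of $T,v,v_*$:
\begin{itemize}
\item[(i)] $\int\|B_\sigma\|_2\dd\sigma\le Cd_1(u)+CA^{1/2}d_2(u)^{1/2}$. If $w\le A$, the same bound holds for $\int\|B_\sigma\|_3\dd\sigma$.
\item[(ii)] For every $\alpha>1$,
\[
\int\|B_\sigma\|_3\dd\sigma\le C_\alpha\Big(A^{2/3}d_3(u)^{1/3}+d_1(u)+A^{1/2}d_2(\br{\rho t}^\alpha u)^{1/2}\Big).
\]
\end{itemize}
\end{lem}

The proof of (ii) combines the bush argument for X-ray transforms \cite{Dr}, Hedberg's inequality \cite{He} and the iteration of Rubio de Francia \cite{RF}.

\begin{proof}
For (i), apply Lemma~\ref{Lav} to $E=\rho uw$ with $r=\rho/2$, and use $\|uw\|_{3/2}\le\|w\|_3^{1/2}\|w^{1/2}u\|_2$.

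For (ii), a change of frame and of time unit reduces us to $v_*=0$ and $|v|=\rho=1$. By Lemma~\ref{Lav}, the part of $w$ where $w\le A\br t^{2\alpha}$ contributes the last two terms. We may thus assume $w\le W_t:=W\one_{W>A\br t^{2\alpha}}$.

\smallskip\noindent\emph{Step 1. A weight.} Choose $r<\infty$ with $\alpha(1-6/r)>1$, and let $1/s=1/3+1/r$, so that $2<s<3$. Set
\[
\mathcal Pg(y)=\sum_{i\ge0}2^{-i}\Big(2^{3i}\int_{|z|\le2^{-i}}g(y+z)^2\dd z\Big)^{1/2}.
\]
Let $\mathcal M$ be the maximal function. The $i$-th term is at most $C2^{-i}\min\{\mathcal M(g^2)^{1/2},2^{3i/s}\|g\|_s\}$. Hence $\mathcal Pg\le C\mathcal M(g^2)^{(1-s/3)/2}\|g\|_s^{s/3}$, and $\|\mathcal Pg\|_r\le C\|g\|_s$.

The sublinear operator $\mathcal T\phi=\mathcal P(W\phi)$ therefore has norm at most $C_0A$ on $L^r$. The function $\phi=\sum_{n\ge0}(2C_0A)^{-n}\mathcal T^n1$ satisfies
\[
\phi\ge1,\qquad\|\phi\|_r\le2,\qquad\mathcal P(W\phi)\le2C_0A\phi .
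\]
With $1/q=1/2-1/r$ we also have
\begin{equation}\label{Wt}
\|W_t\phi\|_2\le2\|W_t\|_q\le2A\br t^{-\alpha(1-6/r)}.
\end{equation}

\smallskip\noindent\emph{Step 2. Lines through a point.} We claim that, for all $t_0$ and almost all $y$,
\begin{equation}\label{bush}
\Big(\int_{\Sp}|v'|^2\Big[\int_0^T(W_t\phi)(y+(t-t_0)v')\dd t\Big]^2\dd\sigma\Big)^{1/2}\le CA\phi(y).
\end{equation}
Here $v'=(v+\sigma)/2$. On each of the sets $\pm\tau>0$, the map $(\tau,\sigma)\mapsto z=\tau v'$ is injective away from $\sigma=-v$, and $|v'|^2\dd\sigma\dd\tau=4\tau^{-2}\dd z$.

Cut the range of $\tau=t-t_0$ into the intervals $2^{-i-1}\le|\tau|\le2^{-i}$, $i\ge0$, and $j\le|\tau|\le j+1$, $j\ge1$. Apply the Cauchy--Schwarz inequality on each interval. The dyadic intervals contribute at most $C\mathcal P(W\phi)(y)$ to \eqref{bush}. On a unit interval, $z$ stays within distance $1$ of a sphere of radius $j/2$, so its range meets $O(j^2)$ periodic cells. This interval contributes at most $C\|W_t\phi\|_2$, where $t$ is its first time in $[0,T]$. By \eqref{Wt} these contributions add up to at most $CA\le CA\phi(y)$. This proves \eqref{bush}.

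\smallskip\noindent\emph{Step 3. Conclusion.} Along each line, H\"older's inequality gives
\[
B_\sigma^3\le\Big(\int wu^3\phi^{-2}\dd t_0\Big)\Big(\int W_t\phi\dd t\Big)^2.
\]
Integrate in $x$ and $\sigma$, set $y=x+t_0v'$, and use \eqref{bush}. We get $\int|v'|^2\|B_\sigma\|_3^3\dd\sigma\le CA^2d_3(u)$. Since $\int|v'|^{-1}\dd\sigma<\infty$, H\"older's inequality in $\sigma$ ends the proof.
\end{proof}

\subsection{The bilinear estimates}

\begin{prop}\label{Pgain}
Let $f,u\ge0$, $a=\min(f,\mu)$ and $b=f-a$. Assume $b^\sharp\le U(x,v)$ and let $N=\|U\|_{3,1}$. Set
\[
D_{q,l}(u)=\int m_l\Big(\int_0^T\!\!\int_{\T^3}u^qRf\Big)^{1/q}\dd v .
\]
Then, with $C$ independent of $T$,
\begin{align*}
\|JG(u,f)\|_{1,k}&\le CD_{1,k}(u),\\
\|JG(u,a)\|_{3,k}&\le CD_{1,k}(u)+CD_{2,k}(u),\\
\|JG(u,b)\|_{2,k}&\le CD_{1,k}(u)+CN^{1/2}D_{2,k}(u),\\
\|JG(u,b)\|_{3,1}&\le CN^{2/3}D_{3,1}(u)+CD_{1,k}(u)+CN^{1/2}D_{2,k}(\br t^{k-1}u).
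\end{align*}
Moreover $\|Ku\|_{1,k}\le C\|u\|_{1,1}$, and $\|JKu\|_{3,k}\le C\br T\|V\|_{2,k}$ whenever $u^\sharp\le V(x,v)$.
\end{prop}

\begin{proof}
Since $m_l(v')\le Cm_l(v)$ for $|v_*|\le|v|$, Minkowski's inequality gives
\[
\|JG(u,w)\|_{q,l}\le C\int_{|v|\ge|v_*|}m_l(v)\int_{\Sp}\|B_\sigma\|_q\dd\sigma\dd v_*\dd v .
\]
Apply Lemma~\ref{Ltwo} with $A=\mu(v_*)$ if $w=a$, and with $A=\|U(\cdot,v_*)\|_3$ and $\alpha=k-1$ if $w=b$. Note that $\br{\rho t}\le2\br v\br t$. The estimates on $G$ then follow from
\[
\int A^{1-1/q}d_q^{1/q}\dd v_*\le\Big(\int A\dd v_*\Big)^{1-1/q}\Big(\int_0^T\!\!\int u^qRf\Big)^{1/q}.
\]

The first bound on $K$ is immediate. For $G(\mu,u)$, Lemma~\ref{Lav} with $E=|v-v_*|\mu(v)u_*$ gives $\int\|B_\sigma\|_3\dd\sigma\le C\br T\br v\mu(v)\|V_*\|_2$. Finally $\mu Ru\le C\br v\mu\int\br{v_*}u_*\dd v_*$, and we apply Lemma~\ref{Lav} on each sphere $|v|=r$.
\end{proof}

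\section{Nonlinear stability}

\subsection{Strategy of the proof}
On a bounded time interval, Proposition~\ref{Pgain} closes without any lower bound on $f$. It gives existence and a superlinear comparison with the linearized flow in $L^1$. To pass from decay in $L^1$ to decay in $\|\cdot\|_{2,k}$, we show that the perturbation cannot hide where the Maxwellian is depleted. We then iterate over intervals of fixed length.

\subsection{The a priori estimate}
Let $f=\mu+h$ be a solution on $[0,T]$, and let $u=|h|$. We have
\[
Dh+hRf=G(h,f)+G(\mu,h)-\mu Rh,\quad\text{hence}\quad Du+uRf\le G(u,f)+Ku.
\]
The function $U=|\hin|+J(G(u,f)+Ku)$ belongs to $\EE$, because $u\le f+\mu$. It satisfies
\begin{equation}\label{kill}
u^\sharp\le U,\qquad J(uRf)\le U,\qquad\text{and so}\qquad D_{q,l}(u)\le\|U\|_{q,l}.
\end{equation}
Set $N_1=\|U\|_{1,k}$, $N_2=\|U\|_{2,k}$ and $N_3=\|U\|_{3,1}$.

\begin{prop}\label{Papriori}
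For every $T$ there are $\eta_T,C_T>0$ such that, if $\|\hin\|_\EE\le\eta_T$, then
\[
N_1\le N_2\le C_T\|\hin\|_{2,k},\qquad N_3\le C_T\|\hin\|_\EE .
\]
\end{prop}

\begin{proof}
From \eqref{Povz}, \eqref{kill} and $f\le\mu+u$ we get
\begin{equation}\label{N1}
(1-\kappa_k)N_1\le\|\hin\|_{2,k}+C\int_0^T\|u\|_{1,k-1}\dd t+CTN_2^2 .
\end{equation}
Next use Proposition~\ref{Pgain}. For $G(u,a)$ and $Ku$ we combine it with $\|\cdot\|_{2,k}\le\|\cdot\|_{3,k}^{3/4}\|\cdot\|_{1,k}^{1/4}$. This yields
\begin{align}
N_2&\le\|\hin\|_{2,k}+CN_3^{1/2}N_2+C\br TN_2^{3/4}N_1^{1/4},\label{N2}\\
N_3&\le\|\hin\|_{3,1}+CN_3^{5/3}+C_T(1+N_3^{1/2})N_2 .\label{N3}
\end{align}
The same inequalities hold on every $[0,t]\subset[0,T]$, and the $N_i$ depend continuously on $t$. As long as $N_3$ is small, \eqref{N1}, Gronwall's lemma and \eqref{N2} give $N_2\le C_T(\|\hin\|_{2,k}+N_2^2)$. Together with \eqref{N3}, this closes a continuity argument.
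\end{proof}

\subsection{Compactness and local existence}

\begin{lem}\label{Lcomp}
Let $f^n$ be solutions on $[0,T]$ with cutoffs $\theta_n\one_{|v|^2+|v_*|^2\le n^2}$, where $\theta_n\to1$ in measure. Assume $\|f^n_{\mathrm{in}}-\mu\|_\EE\le\eta_T$ and $f^n_{\mathrm{in}}\to\fin$ in $\EE$. Then a subsequence converges weakly in $L^1$ to a solution $f$ with datum $\fin$. Along it, $\int f^n\phi\dd v\to\int f\phi\dd v$ in $L^2_{t,x}$ for every bounded $\phi(v)$.
\end{lem}

\begin{proof}
We have $(f^n)^\sharp\le F^n:=f^n_{\mathrm{in}}+JQ^+(f^n,f^n)\le(1+T\nu)\mu+U^n$, with the cutoff understood. So $F^n$ is bounded in $\EE$. Let $\Phi_q(v)=\|F^n(\cdot,v)\|_q$ and $\Phi_0(v)=\|f^n_{\mathrm{in}}(\cdot,v)\|_1$.

\smallskip\noindent\emph{Step 1. The functions $\Phi_1$ are equi-integrable.} As in \cite{MW}, we iterate the gain term. We have $\Phi_1\le\Phi_0+TQ^+(\Phi_2,\Phi_2)$ and $\Phi_2\le\delta\Phi_3+\delta^{-3}\Phi_1$. Hence
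\[
Q^+(\Phi_2,\Phi_2)\le\delta Q^+(\Phi_3,\Phi_2)+\delta^{-3}Q^+(\Phi_0,\Phi_2)+\delta^{-3}TQ^+(Q^+(\Phi_2,\Phi_2),\Phi_2).
\]
The first term has mass $O(\delta)$. In the second, up to a small mass, we may replace $\Phi_0$ by a fixed bounded function with compact support. The result is bounded in $L^2_{loc}$ by \eqref{Carl}.

The third term is a superposition, over triples $(v_1,v_2,v_3)$, of images of $\Sp\times\Sp$ under $(\sigma,\sigma')\mapsto v''$. Here $v'$ is obtained from $(v_1,v_2,\sigma)$ and $v''$ from $(v',v_3,\sigma')$. Since $k>2$ and the kernel vanishes at $v_1=v_2$, we may restrict, up to a small mass, to a compact set of triples with $v_1\ne v_2$.

Differentiating $(v''-v')\cdot(v''-v_3)=0$ shows that the map is a submersion unless $v'=v_3$ or $v''-v_3$ is parallel to $\sigma$. These conditions define a closed null set. Outside a small neighbourhood of it, the image has a bounded density, uniformly for nearby triples. By compactness the third term is equi-integrable.

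\smallskip\noindent\emph{Step 2. The limit.} The set $\{\Phi_3>M\}$ has measure $O(1/M)$. With Step~1 and the weights, this shows that $f^n$ is weakly compact in $L^1$. Also $Df^n$ is bounded in $L^1$. By the $L^1$ averaging lemma \cite{GSR}, the velocity averages of such a sequence are compact in $L^1_{loc}$. They are bounded in $L^3$, so they converge in $L^2$.

Test the gain or the loss term against a bounded continuous function. This gives $\int\chi_nf^nf^n_*\Psi$, with $\Psi$ continuous and $|\Psi|\le C\br v\br{v_*}$. Large velocities are controlled by $\|F^n\|_{2,k}$. On bounded sets, $\Psi$ is a uniform limit of sums of tensor products. So both terms converge to those of $f$. Finally $JQ^+(f,f)\in\EE$ by lower semicontinuity.
\end{proof}

Let $\|\hin\|_\EE\le\eta_T$. Following \cite{DL}, take $\theta_n=\min(1,n/\int f^n\dd v)$, with datum $\mu+\hin\one_{|v|+|\hin|\le n}$. The nonlinearity is globally Lipschitz in $L^1$, so there is a global $f^n\ge0$. It conserves mass, whence $\theta_n\to1$ in measure, and it equals $\mu$ for $|v|>n$.

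By symmetry, at the cost of a factor $2$, we can restrict the plane in \eqref{Carl} to the disc of centre $v$ and radius $|v-v'|$. This bounds the truncated gain by $C_n\|f^n\|_\infty$. So $f^n$ is bounded and is a solution with cutoff. Lemma~\ref{Lcomp} now provides \emph{a solution on $[0,T]$}.

\subsection{Comparison with the linearized flow}
Let $\LL g=-v\cdot\nabla_xg-\nu g+G(g,\mu)+G(\mu,g)-\mu Rg$, and let $\Pi$ be the spectral projection on its kernel. Thus $\Pi g=0$ if and only if $g$ has zero total mass, momentum and energy.

We use the following from \cite[Theorem 4.2 and its proof]{GMM}. The operator $\LL$ generates a semigroup on $L^1_{x,v}(m_l)$ for every $l>2$. Its spectral gap $\lambda$ in $L^2(\mu^{-1/2})$ lies in $(0,\nu_0)$, and for all large $l$
\begin{equation}\label{GMMlin}
\|e^{t\LL}(1-\Pi)g\|_{1,l}\le Ce^{-\lambda t}\|g\|_{1,l}.
\end{equation}

\begin{lem}\label{Llin}
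Estimate \eqref{GMMlin} holds for every $l>2$.
\end{lem}

\begin{proof}
We use the factorization of \cite{GMM} with $\mathcal A=M\one_{|v|\le M}$ and $\mathcal B=\LL-\mathcal A$. By \eqref{Povz},
\[
\int m_l\,\mathrm{sign}(g)\,\mathcal Bg\le\int m_l\big(C-(1-\kappa_l)\nu-\mathcal A\big)|g|\le-2\lambda\|g\|_{1,l}
\]
for $M$ large. The operator $\mathcal A$ gains every weight. We conclude with
\[
e^{t\LL}(1-\Pi)=(1-\Pi)e^{t\mathcal B}+\int_0^te^{(t-s)\LL}(1-\Pi)\mathcal Ae^{s\mathcal B}\dd s.\qedhere
\]
\end{proof}

From now on, fix $l$ with $\max(2,k-1)<l<k$, and let $\vartheta=(k-l)/2$.

\begin{lem}\label{Lcompare}
If $\|\hin\|_\EE\le\eta_T$, then $\sup_{t\le T}\|h_t-e^{t\LL}\hin\|_{1,l}\le C_T\|\hin\|_{2,k}^{1+\vartheta}$.
\end{lem}

\begin{proof}
Define $\Gamma$ by
\[
\int\Gamma(u,w)\phi=\int_{|v|\ge|v_*|}\int_{\Sp}uw_*|v-v_*|\,\big(\phi(v')+\phi(v'_*)-\phi-\phi_*\big).
\]
Then $\|\Gamma(u,w)\|_{1,l}\le C\||u|R|w|\|_{1,l}$ and $Q(f,f)=\Gamma(h,f)+\Gamma(\mu,h)$. Let $g=h\one_{|v|\le V}$, with $V\ge1$. It satisfies
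\[
\partial_tg-\LL g=\Gamma(h-g,f)+\Gamma(\mu,h-g)-\one_{|v|>V}Q(f,f)+\Gamma(g,h).
\]
In $L^1(0,T;L^1_{x,v}(m_l))$, the first three terms are bounded by $C_TV^{l-k}N_1$, by \eqref{kill}. The last one is bounded by $C_TVN_2^2$. Also $\|h_t-g_t\|_{1,l}\le CV^{l-k}N_1$. Apply Duhamel's formula with $V=\|\hin\|_{2,k}^{-1/2}$.
\end{proof}

\subsection{Dissipativity outside the depleted set}
Let $\varrho=\int h_-\dd v\in[0,1]$ and $\Omega=\{(t,x):\varrho>\delta\}$.

\begin{lem}\label{Ldep}
For every $\delta>0$ there is $T_0$ such that, for every $T$ and for $\|\hin\|_\EE$ small in terms of $T$ and $\delta$,
\[
\|J(\one_\Omega\one_{t\ge T_0}u)\|_{2,k}\le C_{T,\delta}N_2N_3 .
\]
\end{lem}

\begin{proof}
Choose $V$ and $T_0$ such that $\int_{|v|>V}\mu+e^{-\nu_0T_0}\le\delta/4$. The constants below may depend on $T$ and $\delta$. For $0<s\le T$ let $A_sg(x)=\int_{|v_*|\le V}g(x-sv_*)\dd v_*$. For $g\ge0$ and $|e|\ge1$,
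\begin{equation}\label{As}
\|A_sg\|_2\le C\|g\|_2,\qquad\|A_sg\|_\infty\le Cs^{-3/q}\|g\|_q,\qquad\int_0^TA_sg(x+te)\dd t\le Cs^{-2/3}\|g\|_3 .
\end{equation}
For the last bound, note that the line spends a time at most $Cs$ in a ball of radius $sV$. So $\int_0^TA_s(g^3)(x+te)\dd t\le Cs^{-2}\|g\|_3^3$, and we apply H\"older's inequality.

Since $Dh+\nu h=Q^+(f,f)-Q^+(\mu,\mu)-fRh$, we have
\[
Dh_-+\nu h_-\le2Q^+(h_-,\mu)+\mu Ru .
\]
By \eqref{Carl} and $h_-\le\mu$, we have $Q^+(h_-,\mu)\le C\varrho^{2/3}$, and $\|\varrho^{2/3}\|_6\le N_1^{1/6}$. Apply Duhamel's formula, \eqref{As} with $q=6$, and $u^\sharp\le U$. For $t\ge T_0$ we get
\[
\varrho(t,x)\le\frac\delta4+CN_1^{1/6}+C\Theta(t,x),\qquad\Theta=\int_{\R^3}\br w\int_0^T\big(A_sU(\cdot,w)\big)(x-(t-s)w)\dd s\dd w .
\]
So $\Theta\ge2c>0$ on $\Omega\cap\{t\ge T_0\}$.

Fix $v$ and split $\Theta=\Theta_1+\Theta_2$, according to whether $|w-v|\ge1$ or $|w-v|<1$. By \eqref{As}, $\int_0^T\Theta_1(t,x+tv)\dd t\le CN_3$. Next let
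\[
\omega=\int_{|w-v|<1}\br w\|U(\cdot,w)\|_2\dd w\le C\br v^{1-k}N_2 .
\]
At each time, the part $s>s_0$ of $\Theta_2$ is at most $Cs_0^{-1/2}\omega$, and the part $s<s_0$ has $L^2$ norm at most $Cs_0\omega$. Take for $s_0$ a large multiple of $\omega^2$. Chebyshev's inequality gives $|\{x:\Theta_2(t,x)\ge c\}|\le C\omega^6$. By H\"older's inequality,
\[
\|J(\one_\Omega\one_{t\ge T_0}u)(\cdot,v)\|_2\le CN_3\|U(\cdot,v)\|_2+C\omega\|U(\cdot,v)\|_3 .
\]
It remains to integrate against $m_k$.
\end{proof}

\begin{lem}\label{Ldiss}
Fix $\lambda_1\in(\lambda,\nu_0)$. There is $C$ such that, for every $T$ and for $\|\hin\|_\EE$ small in terms of $T$,
\[
\|h_T\|_{2,k}\le C\br T^4e^{-\lambda_1T}\|\hin\|_{2,k}+C_T\sup_{t\le T}\|h_t\|_{1,l}.
\]
\end{lem}

\begin{proof}
Since $h_-\le\mu$, we have $Rh_-\le C\nu\varrho^{1/2}$. Fix $\delta$ so small that $\lambda_1\le c_1\nu_0\nu^{-1}Rf$ outside $\Omega$, for some $c_1<1$. Set
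\[
\tilde u=e^{\lambda_1t}u,\qquad U_0=|\hin|+\lambda_1J(\one_\Omega\tilde u),\qquad\tilde U=U_0+J(G(\tilde u,f)+K\tilde u),\qquad\tilde N_q=\|\tilde U\|_{q,k}.
\]
Use Proposition~\ref{Papriori} on $[0,T_0]$ and Lemma~\ref{Ldep} afterwards. If $N_3$ is small in terms of $T$, we get $\|U_0\|_{2,k}\le C\|\hin\|_{2,k}$, with $C$ independent of $T$.

The inequality for $u$ gives $\tilde u^\sharp(t)+\int_0^t\big(\tilde u(Rf-\lambda_1\one_{\Omega^c})\big)^\sharp\le\tilde U$. Hence
\[
\tilde u^\sharp\le\tilde U,\qquad(1-c_1\nu_0/\nu)J(\tilde uRf)\le\tilde U,\qquad J(\tilde uRf)\le\tilde U+\lambda_1J\tilde u .
\]
In particular $D_{q,k}(\tilde u)\le C\tilde N_q$. Use the second inequality for large $|v|$ and the third for bounded $|v|$. We obtain $\kappa_k\|J(\tilde uRf)\|_{1,k}\le\kappa'\tilde N_1+C\int_0^T\|\tilde u\|_{1,l}\dd t$, with $\kappa'<1$. The proofs of \eqref{N1} and \eqref{N2} now give
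\begin{align*}
\tilde N_1&\le C\|\hin\|_{2,k}+C\int_0^T\|\tilde u\|_{1,l}\dd t+CTN_2\tilde N_2,\\
\tilde N_2&\le C\|\hin\|_{2,k}+C\br T^4\tilde N_1 .
\end{align*}
For $N_2$ small the quadratic term is absorbed. Finally $e^{\lambda_1T}\|h_T\|_{2,k}\le\tilde N_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
Fix $T$ so large that the first coefficient in Lemma~\ref{Ldiss} is at most $e^{-\lambda T}/2$. Decrease $\eta_T$ so that all the lemmas apply. Constants may now depend on $T$. Consider a solution on $[0,(j+1)T]$ such that $\|h_{iT}\|_\EE\le\eta_T$ for $i\le j$, and let $z_i=e^{\lambda iT}\|h_{iT}\|_{2,k}$.

\smallskip\noindent\emph{Step 1. Rate of decay.} By the conservation laws, $\Pi$ annihilates $\hin$ and the error in Lemma~\ref{Lcompare} on each interval. We sum these errors using Lemma~\ref{Llin} and insert the result in Lemma~\ref{Ldiss}. For $i\le j$ this gives
\[
z_{i+1}\le\frac{z_i}2+Cz_0+C\sum_{i'\le i}e^{-\vartheta\lambda i'T}z_{i'}^{1+\vartheta}.
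\]
If $z_0$ is small, then $z_i\le Cz_0$ for $i\le j+1$, with $C$ independent of $j$. Proposition~\ref{Papriori} covers the intermediate times.

\smallskip\noindent\emph{Step 2. The critical norm.} Let $U$ and $N_3$ now refer to the whole interval $[0,t]$, with $t\le(j+1)T$. In Proposition~\ref{Pgain}, we bound $D_{3,1}(u)$ by $N_3$. We estimate $D_{1,k}$, $D_{2,k}$ and $JKu$ interval by interval, using Proposition~\ref{Papriori} and Step~1. This gives
\[
N_3\le\|\hin\|_{3,1}+CN_3^{5/3}+C(1+N_3^{1/2})\,z_0\sum_{i\ge0}\br i^{k-1}e^{-\lambda iT}.
\]
By continuity in $t$, we have $N_3\le C\|\hin\|_\EE$, uniformly in $j$.

For $\eta$ small we deduce $\|h_{(j+1)T}\|_\EE\le\eta_T$. So the solution can be continued and the argument repeated. This proves (i) and the estimates in (ii). Finally $u^\sharp(t)$ is dominated by a fixed element of $\EE$ and tends to $0$ in $\|\cdot\|_{2,k}$. It therefore tends to $0$ in $\EE$.

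\smallskip\noindent\emph{Step 3. Uniqueness.} We argue in the spirit of the weak--strong principle of Lions \cite{L}. Let $f,g$ be solutions with the same datum, $g$ being as in (iii). Set $d=f-g$ and $a=\min(f,g)$. Since $ff_*-gg_*=ad_*+da_*+d_+d_{+*}-d_-d_{-*}$, we have
\[
D|d|\le Q(a,|d|)+Q(|d|,a)+Q(d_+,d_+)+Q(d_-,d_-)+2aR|d| .
\]
Integrate against $m_2$. By conservation of mass and energy only the last term remains, so
\[
\frac{\mathrm d}{\mathrm dt}\|d\|_{1,2}\le C\|g\|_{L^\infty_xL^1_v(m_3)}\|d\|_{1,2}.
\]
Hence $d=0$. \qed

\section{Non-uniqueness}

\subsection{Strategy of the proof}
We build a sequence of stages. Stage $n$ acts at times of order $100^{-n}$ and consists of two thin beams, a projectile and a target. Scattered particles leave the beams almost at once, so the beams destroy each other along a narrow front.

The dense head of the next target, called its detector, travels beside the expected position of this front. If the front is there, the scattered particles erode the detector, and this displaces the next front. If the front is displaced, the detector stays intact and the next front is in place. Thus stage $n$ does the opposite of stage $n+1$. There is no earliest stage, so both alternating patterns are possible.

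\subsection{The initial datum}
Write $x=(y,x_3)$ and $v=(v_\perp,v_3)$, and let $|x|$ be the distance to $0$ in $\T^3$. Fix a small $d>0$ and then a large integer $n_0$. Set
\[
\eps=100^{-n},\quad\ell=\eps^{17},\quad\alpha=\eps^{-4},\quad\beta=\eps^{-8},\quad\gamma=\eps^{-41/4},\quad s=e^{-1/\ell},\quad M=\beta\eps\ell^2 .
\]
The index $n$ is written only when needed. We shall use
\begin{equation}\label{num}
\beta^2\ell=\eps,\quad\alpha\gamma\le\beta^2,\quad\beta\ell M=\eps^2\ell^2,\quad\gamma\ell M=\eps^{-1/4}\ell^2,\quad\sum_j\gamma_j\min(\ell_j,\eps)\le C\eps^{1/3}.
\end{equation}
The last bound holds because $\gamma_j\ell_j=\ell_j^{27/68}$. Constants do not depend on $n$, on $n_0$, or on the truncation index $N$ below. A term is $O(\eps^\infty)$ if it is at most $C_{a,d}\,\eps^a$ for every $a$.

Let $y_n=(10\ell,0)$. The tubes $\mathcal C_n=\{|y-y_n|\le3\ell\}$ are disjoint. With $\zeta_n$ to be chosen, define
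\[
z_n(t,x)=(-1)^n(x_3-\zeta_n)+t/4,\qquad\xi_n=t-\eps-z_n .
\]
The coordinate $\xi_n$ is constant for the velocity $\frac34(-1)^ne_3$, and $z_n$ is constant for the velocity $-\frac14(-1)^ne_3$. Let $\varphi^p$ and $\varphi^q$ be the uniform densities of mass $1/4\pi$ on the balls of radius $s$ about these two velocities, respectively. Let $A$ and $B$ be continuous and vanish on $(-\infty,0]$, with
\[
A'=\alpha\one_{[0,\eps]}+\beta\one_{[\eps,2\eps]},\qquad B'=\gamma\one_{[0,1/\beta]}+\beta\one_{[1/\beta,\eps/2]}.
\]
The \emph{projectile} and the \emph{target} are
\[
p_n(0)=A'(\xi_n)\one_{|y-y_n|\le2\ell}\,\varphi^p,\qquad q_n(0)=B'(z_n)\one_{|y-y_n|\le\ell}\,\varphi^q .
\]
We call the part of density $\alpha$ the \emph{precursor}, the part of density $\gamma$ the \emph{detector}, and the parts of density $\beta$ the \emph{bodies}.

Where the two bodies overlap, $A(\xi_n)-B(z_n)=2\beta(z_n^*(t)-z_n)$, with $z^*_n(t)=t/2-\eps+c_n$ and a constant $c_n=O(\eps^5)$. The line $z_n=z_n^*$ is the expected front. We choose the sequence $\zeta_n\to0$ so that
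\begin{equation}\label{align}
z_{n-1}=\frac1{2\beta_{n-1}}-(z_n-z_n^*).
\end{equation}
This is possible because the two sides differ by a constant. It gives $|\zeta_{n-1}-\zeta_n|=(1+o(1))\eps_n$, hence $0.9\,\eps_{n+1}\le|\zeta_n|\le1.1\,\eps_{n+1}$. For $t\le1/4$, the free trajectories have the following properties.
\begin{itemize}
\item[\bf(G1)] The beams of stage $j$ stay in $\mathcal C_j$. So do the products of collisions within one beam.
\item[\bf(G2)] The two beams of stage $j$ meet only for $\eps_j/2<t\le4\eps_j$ and $|x_3|\le2\eps_j$. Until time $3\eps_j/2$, only the precursor meets the target.
\item[\bf(G3)] For $j\ge n+2$, they meet at an axial distance at least $c\eps_n$ from detector $n$.
\end{itemize}

The datum is
\[
\fin=r_{\mathrm{in}}+\sum_{n\ge n_0}\big(p_n(0)+q_n(0)\big),\qquad r_{\mathrm{in}}=(1+\pi_0(v))\,\mu\,\one_{|x|>d}.
\]
Here $\pi_0$ is the combination of $1,v,|v|^2$, restricted to $|v|\le1$, that normalizes $\fin$. It is uniformly small. Since $\beta^4\ell^2\eps=\eps^3$ and $\gamma^4\ell^2/\beta=\eps$,
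\begin{equation}\label{small}
\|\fin-\mu\|_{4,k}\le C\big(d^{3/4}+\eps_{n_0}^{1/4}\big).
\end{equation}

Let $f^N$ be the solution with cutoff $\one_{|v|^2+|v_*|^2\le N^2}$ whose datum keeps only the stages $n\le N$. The collision operator is then bounded on $L^1_vL^\infty_x$, so $f^N$ exists as long as this norm stays finite. We write $f^N=r+\sum(p_n+q_n)$, where
\begin{gather*}
Dp_n=-p_nRf^N,\qquad Dq_n=-q_nRf^N,\qquad Dr+rRf^N=S_0+S_1+S_2,\\
S_0=\sum_j\big(Q^+(p_j,p_j)+Q^+(q_j,q_j)\big),\qquad S_1=2\sum_jQ^+(p_j,q_j),\\
S_2=2\sum_jQ^+(r,p_j+q_j)+Q^+(r,r).
\end{gather*}

We need two elementary bounds. For $0<t_0\le1$,
\begin{equation}\label{elem}
|v-v_*|\int_{\Sp}\frac{\dd\sigma}{|v'_\perp|}\le C,\qquad\int_0^\infty\one_{\mathcal C_j}(x\pm\tau v)\,e^{-\tau\br v/t_0}\dd\tau\le\frac{C\ell_j}{|v_\perp|}.
\end{equation}
The first holds because $\int_{|y|<1}|y-y_0|^{-1}(1-|y|^2)^{-1/2}\dd y$ is bounded in $y_0\in\R^2$. For the second, each crossing of $\mathcal C_j$ lasts at most $6\ell_j/|v_\perp|$, and two crossings are separated by a time at least $1/(2|v|)$.

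\subsection{Pointwise estimates}

\begin{lem}\label{Lpt}
There is $t_0>0$ such that every $f^N$ exists on $[0,t_0]$ and $\int e^{3\br v}\sup_{t,x}r\dd v\le C$. Moreover $q_n\le\beta\varphi^q$ for $t\ge3\eps/2$.
\end{lem}

\begin{proof}
Let $\omega=e^{(4-t/t_0)\br v}$ and $X=\int\sup_{t\le t_*,\,x}(\omega r)\dd v$. The quantity $X$ is continuous in $t_*\le t_0$, and initially $X\le X_0:=2\int e^{4\br v}\mu$. We assume $X\le3X_0$ and show that $X\le2X_0$.

\smallskip\noindent\emph{Step 1. The precursor consumes the detector.} Let $\tau_i=\eps+iC_1\alpha^{-1}|\log\eps|$. We claim that, for $i\le\lceil\gamma/\beta\rceil$ and $t\ge\tau_i$, we have $q_n\le\beta\varphi^q$ on the trajectories that start in $\{z_n\le i/\gamma\}$. This is trivial for $i=0$.

Assume the claim for some $i<\gamma/\beta$. Consider a point of a trajectory of the next slice, at a time in $[\tau_i+3/\beta,\tau_{i+1}]$. Every trajectory through this point with velocity in $\mathrm{supp}\,\varphi^p$ belongs to the precursor and reached the target after $\tau_i$. It has met target density at most $\beta$ over a length $2/\beta$, and at most $\gamma$ over a length $2/\gamma$. Its absorption by $r$ and $p_n$ is also bounded.

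Thus $p_n\ge c\alpha\varphi^p$ at this point, and the slice decays at a rate at least $c\alpha$. For $C_1$ large the claim follows for $i+1$. The total time used is $O(\eps^{7/4}|\log\eps|)\le\eps/2$.

By (G2) and \eqref{num}, it follows that $p_n(v)q_n(v_*)\le\beta^2\varphi^p(v)\varphi^q(v_*)$ at all times.

\smallskip\noindent\emph{Step 2. The scattered particles.} For $t'\le t$,
\[
\omega(t,v')\le\omega(t',v)\,\omega(t',v_*)\,e^{-(t-t')(\br v+\br{v_*})/t_0}.
\]
Insert this in Duhamel's formula for $r$ and drop the loss term. Use \eqref{elem} for $S_1$ and for the first part of $S_2$. We get
\[
X\le X_0+Ct_0X^2+CX\sum_{j\ge n_0}\gamma_j\ell_j+C\sum_{j\ge n_0}(\beta_j^2\ell_j+\gamma_j^2s_j).
\]
This is at most $2X_0$ for $t_0$ small and $n_0$ large.
\end{proof}

From now on we assume $8\eps_{n_0}\le t_0$.

\subsection{Integral estimates}
Let $E_n(t,x)=\int p_nRq_n\dd v$ be the collision rate of stage $n$. Let $Z'_n\subset Z_n$ be the subsets of $[0,4\eps]\times\mathcal C_n$ where $|z_n-z_n^*|$ is at most $1/\beta_n$ and $1/\beta_{n-1}$, respectively. We say that stage $n$ is
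\[
\text{\emph{on} if }\int_{Z'_n}E_n\ge\frac M{100},\qquad\text{\emph{off} if }\int_{Z_n}E_n\le\eps M .
\]
The absent stage $N+1$ is off. In the next lemma, integrals are over $[0,4\eps]\times\T^3\times\R^3$.

\begin{lem}\label{Lint}
We have $\int p_nR(r+p_n)\le C\eps^2\ell^2$. If stage $n+1$ is off, then also $\int q_nR(r+q_n)\le C\eps^{1/12}\ell^2$.
\end{lem}

\begin{proof}
The terms $p_nRp_n$ and $q_nRq_n$ contribute $O(\eps^\infty)$.

\smallskip\noindent\emph{Step 1. A localized estimate.} Let
\[
\psi=\exp\Big(\Big(2-\frac t{4\eps}\Big)\br v-\frac{|x|}{8\eps}\Big),\qquad[S]=\int\psi\,\frac{\br v}{|v_\perp|}\,S .
\]
Then $D\psi\le-\br v\psi/(8\eps)$. Let $\II S$ solve $D\II S=S$ with zero datum. For $S\ge0$, \eqref{elem} gives
\begin{equation}\label{IS}
\int\psi\br v\,\II S\le C\eps[S],\qquad\int\one_{\mathcal C_j}\psi\br v\,\II S\le C\min(\ell_j,\eps)[S].
\end{equation}
We have $r\le r_{\mathrm{in}}(x-tv,v)+\II(S_0+S_1+S_2)$, and we treat the four terms in turn.

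The first obeys \eqref{IS} with $Ce^{-d/(8\eps)}$ in place of $[S]$.

By (G1), $\II S_0$ is supported in the tubes, and $\int\one_{\mathcal C_j}\psi\br v\II S_0\le C\gamma_j^2s_je^{-\ell_j/(2\eps)}$. These bounds have sum $O(\eps^\infty)$, even after multiplication by $\gamma_j$, because $\frac1{2\ell_j}+\frac{\ell_j}{2\eps}\ge\eps^{-1/2}$.

Only the stages $j\ge n$ contribute to $S_1$, and each collision removes a projectile particle. Hence $[S_1]\le C\sum_{j\ge n}M_j\le CM$.

Finally $\psi(v')\le\psi(v)e^{2\br{v_*}}$. So \eqref{elem}, Lemma~\ref{Lpt}, \eqref{IS} and \eqref{num} give
\[
[S_2]\le C\int\Big(1+\sum_j\gamma_j\one_{\mathcal C_j}\Big)\psi\br v\,r\le C\eps^{1/3}\big([S_1]+[S_2]\big)+O(\eps^\infty).
\]
The middle term is finite, since there are finitely many stages. Therefore $[S_2]\le C\eps^{1/3}M$.

On the spatial support of the beams of stage $n$ we have $\psi\ge c$, and their absorption rate satisfies $Rr\le C\int\br vr\dd v$. By \eqref{IS} and \eqref{num},
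\[
\int\big(p_n+\min(q_n,\beta\varphi^q)\big)Rr\le C\beta\ell M=C\eps^2\ell^2 .
\]

\smallskip\noindent\emph{Step 2. The detector.} By Lemma~\ref{Lpt}, the rest of $q_n$ is supported in the detector and in $t\le3\eps/2$. Its contribution is at most $C\gamma\ell([S_1']+[S_2])+O(\eps^\infty)$. Here $S'_1$ is the part of $S_1$ whose trajectories meet the detector before time $3\eps/2$.

Stage $n$ contributes at most $C\alpha\eps\ell^2=C\eps^4M$ to $[S_1']$, by (G2). Collisions in $Z_{n+1}$ contribute at most $C\eps M$, because stage $n+1$ is off.

By \eqref{align} and (G3), all other collisions occur at an axial distance at least $1/(3\beta)$ from the detector, and at a transverse distance at most $C\ell$. Their products reach it only if $|v'_\perp|\le C\beta\ell=C\eps^9$. Up to $O(s)$, the collision spheres have radius $1/2$ and are centred on the axis. The integral of $|v'_\perp|^{-1}$ over these directions is therefore $O(\eps^9)$.

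So $[S'_1]\le C\eps M$, and the total is at most $C\gamma\ell\,\eps^{1/3}M=C\eps^{1/12}\ell^2$.
\end{proof}

\subsection{Alternation of the stages}

\begin{lem}\label{Lalt}
Let $n_0\le n\le N$. If stage $n+1$ is off, then stage $n$ is on. If stage $n+1$ is on, then stage $n$ is off.
\end{lem}

\begin{proof}
We drop the index $n$.

\smallskip\noindent\emph{Step 1. Comparison with an explicit solution.} Let $I(z)\in[0,1]$ have total variation $O(\eps^{-C})$, and let $\bar B(z)=\int_0^zB'(1-I)$. Define
\[
\bar P=\frac{A'e^{A}}{e^{A}+e^{\bar B}-1},\qquad\bar T=\frac{\bar B'e^{\bar B}}{e^{A}+e^{\bar B}-1},\qquad\bar p=\bar P\varphi^p,\qquad\bar q=\bar T\varphi^q .
\]
Here $A=A(\xi)$ and $\bar B=\bar B(z)$, replaced by $0$ for $|y-y_n|>2\ell$ and $|y-y_n|>\ell$, respectively. One checks that $(\partial_t+\partial_z)\bar P=\partial_t\bar T=-\bar P\bar T$ in the variables $(t,y,z)$. This is the classical solution of the two-speed annihilation system (compare \cite{Ha}).

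The sup norms and total variations of $\bar P$ and $\bar T$ are $O(\eps^{-C})$. Mollifying in $x$ at scale $\sqrt s$ changes $\bar p$ and $\bar q$ by $O(\eps^\infty)$ in $L^1$. After this mollification, $D\bar p=-\bar pR\bar q$ and $D\bar q=-\bar qR\bar p$ hold up to $O(\eps^\infty)$ in $L^1$. Let
\[
\Delta_1=\|(\bar p-p)_+\|_{L^1}+\|(q-\bar q)_+\|_{L^1},\qquad\Delta_2=\|(p-\bar p)_+\|_{L^1}+\|(\bar q-q)_+\|_{L^1}.
\]
The collisions between the two beams contribute to $\Delta_1'$ the amount
\[
4\pi\int|v-v_*|\,(pq_*-\bar p\bar q_*)\big(\one_{\bar p>p}-\one_{q_*>\bar q_*}\big)\le0,
\]
and likewise for $\Delta_2'$. Hence, for $t'\le t\le4\eps$,
\begin{equation}\label{Delta}
\begin{aligned}
\Delta_1(t)&\le\Delta_1(t')+\int pR(r+p)+O(\eps^\infty),\\
\Delta_2(t)&\le\Delta_2(t')+\int qR(r+q)+O(\eps^\infty).
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 2. Stage $n+1$ is off.} Take $I=0$ and $t'=0$. By Lemma~\ref{Lint}, $\Delta_1+\Delta_2\le C\eps^{1/12}\ell^2$.

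Consider the part of $Z'_n$ where $9\eps/4\le t\le11\eps/4$ and $|y-y_n|\le\ell$. It has measure $\pi\eps\ell^2/\beta$. There $|A-B|\le2$, so $\bar P\bar T\ge\beta^2/10$. By Lemma~\ref{Lpt}, all beam densities are at most $\beta$ there. Thus
\[
\int_{Z'_n}E_n\ge\frac1{4\pi}\,\frac{\beta^2}{10}\,\frac{\pi\eps\ell^2}\beta-C\beta\eps\,\eps^{1/12}\ell^2\ge\frac M{100}.
\]

\smallskip\noindent\emph{Step 3. Stage $n+1$ is on: erosion.} With $c_2>0$ small, take
\[
I(z)=\frac{c_2}{\ell^2}\int_{Z'_{n+1}}E_{n+1}(t',x')\,\one_{|z_n(t',x')-z|\le\ell}\dd t'\dd x' .
\]
By \eqref{align}, $I$ is supported in $(0,1/\beta)$. Its total variation is at most $CM/\ell^2$, and $I\le C\beta^2\ell\eps\le1/2$. Since stage $n+1$ is on,
\begin{equation}\label{eros}
\gamma\int I\dd z\ge c\gamma M/\ell=c\eps^{-1/4}.
\end{equation}

Follow a trajectory $x+tw$ of the detector, and let $z=z_n(0,x)$. Take a point $(t',x')$ counted in $I(z)$, and put $Y=x+t'w-x'$. Then $|Y_3|\le2\ell$ and $8\ell\le|Y_\perp|\le12\ell$.

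Up to $O(s)$, the collision spheres of stage $n+1$ have radius $1/2$ and centre $w$. So the image of $\mathrm d\tau\dd\sigma$ under $(\tau,\sigma)\mapsto\tau(v'-w)$ has density at least $c\ell^{-2}$ at $Y$. The corresponding flights have $\tau\le C\ell$ and $|v'_\perp|\ge c$. Along them, $\int Rf^N\le C+C\sum_j\gamma_j\ell_j\le C$.

Keep only these flights in Duhamel's formula for $r$. For $c_2$ small and almost every $(x,w)$ we obtain
\[
\int_0^{\eps/2}Rr(t,x+tw,w)\dd t\ge2I(z).
\]
Since $e^{-2I}\le1-I$, we have $q^\sharp(\eps/2)\le(1-I)q(0)$. With Lemma~\ref{Lint}, this gives $\Delta_1(\eps/2)\le C\eps^2\ell^2$. By \eqref{Delta}, the same bound holds on $[\eps/2,4\eps]$.

\smallskip\noindent\emph{Step 4. Stage $n+1$ is on: displacement.} Collisions that involve the precursor or the detector are bounded in number by the masses of these parts, hence by $C\eps^4M$.

Where the bodies overlap in $Z_n$, we have $|A-B|\le C$, and $\bar B\le B-c\eps^{-1/4}$ by \eqref{eros}. There $\bar T\le\beta e^{\bar B-A}=O(\eps^\infty)$. The layers of width $O(s)$ created by the spread of velocities also contribute $O(\eps^\infty)$. Consequently
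\[
\int_{Z_n}E_n\le C\eps^4M+C\beta\eps\sup_{[\eps/2,4\eps]}\Delta_1+O(\eps^\infty)\le C\eps^2M\le\eps M.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
By Lemma~\ref{Lalt}, stage $n_0$ of $f^N$ is on if $N-n_0$ is even, and off if $N-n_0$ is odd. With $n=n_0$, set
\[
\Lambda(f)=4\pi\int_{Z_n}\Big(\int_{\mathrm{supp}\,\varphi^p}f\dd v\Big)\Big(\int_{\mathrm{supp}\,\varphi^q}f\dd v\Big)\dd t\dd x .
\]
By Lemma~\ref{Lpt}, the terms containing $r$ contribute $O(\eps M)$. Hence $\Lambda(f^N)=\int_{Z_n}E_n+O(\eps M)$.

Choose $d$ and $n_0$ so that \eqref{small} is small enough. Apply Lemma~\ref{Lcomp} on $[0,t_0]$ along each parity of $N-n_0$. We obtain two solutions with datum $\fin$. Velocity averages converge in $L^2$, so $\Lambda$ passes to the limit. It is at least $M/200$ for one solution and at most $C\eps M$ for the other. Thus the two solutions differ.

Both are bounded in $\|\cdot\|_{4,k}$ on $[0,t_0]$, by Lemma~\ref{Lpt} and \eqref{small}. By Proposition~\ref{Papriori} and the conservation laws, their values at $t_0$ satisfy the hypotheses of Theorem~\ref{T1}. So both extend to global solutions. \qed

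\subsection{Open questions}
For $4<p<\infty$, Theorem~\ref{T1} gives global solutions for small perturbations in $L^1_vL^p_x(m_k)$, but we do not know whether they are unique. The exponent $4$ is not optimized. Our parameters need $\gamma\ell M\gg\ell^2$, and this construction does not reach large $p$.

We also do not know whether the weight $m_k$ is propagated in $L^3_x$, or whether the decay in $L^3_x$ is exponential. The case $k=2$, and stability for $p<3$, remain open as well.

\end{document}
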